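\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\bpi}{\boldsymbol\pi}\newcommand{\bv}{\mathbf v}\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}\newcommand{\fsp}{\mathfrak{sp}_4}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\GL}{\mathrm{GL}}
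\newcommand{\rO}{\mathrm O}\newcommand{\SO}{\mathrm{SO}}\newcommand{\rU}{\mathrm U}
\newcommand{\St}{\mathrm{St}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\val}{\operatorname{val}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sad}{s_{\mathrm{ad}}}\newcommand{\Pm}{P^{\mathrm{mot}}}

\begin{document}
\title[The Bloch--Kato formula for twisted standard $L$-values]
{The Bloch--Kato formula for twisted standard $L$-values of Siegel modular forms of genus $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGSp}_4(\A)$, holomorphic of weight $k_1\geq k_2\geq3$, and let $\xi$ be any odd quadratic character. We prove the $p$-part of the Tamagawa Number Conjecture for $L(1,\St(\pi)\otimes\xi)$, with Deligne's period, for ordinary primes $p$ outside a finite set, under irreducibility and minimality conditions on the residual Galois representation. At non-ordinary primes we prove one divisibility. The main step is the $p$-primitivity of the theta lift from $\Sp_4$ to a definite $\rO_6$, which we deduce from Eisenstein congruences on $\Sp_{10}$.
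\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\pi$ be the automorphic representation of a Siegel cusp form of genus $2$, and $\xi$ the character of an imaginary quadratic field $E$. The subject of this article is the power of a prime $p$ in the critical value $L(1,\St(\pi)\otimes\xi)$. For $\pi$ ordinary of square-free level $N$ and $E=\Q(\sqrt{-N})$, X.~Zhang \cite{Zh} obtained, under Taylor--Wiles hypotheses, an identity
\[
\frac{L^{Np\infty}(1,\St(\pi)\otimes\xi)\,\widetilde L_{Np\infty}(1,\St(\pi)\otimes\xi)}{P_{\pi^\vee}}
=\chi\big(\Sel(\rho_\pi^{\mathrm{st}}\otimes\xi)\big)
\]
up to $p$-adic units. Here $\chi$ denotes a generator of the Fitting ideal and $P_{\pi^\vee}$ is an automorphic period. The factor $\widetilde L_\infty$ is an unevaluated zeta integral, divided by the unknown powers of $p$ which divide two theta lifts \cite[\S6.4]{Zh}. The identity therefore does not determine the order of the Selmer group. We remove the unknown factor, allow any level and any $E$, and replace the automorphic period by the motivic one.

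Our setting is as follows. Let $\pi$ be a cuspidal automorphic representation of $\GSp_4(\A)$ with trivial central character and cuspidal transfer to $\GL_4$, such that $\pi_\infty$ is the holomorphic discrete series of weight $(k_1,k_2)$, $k_1\geq k_2\geq3$. Changing $\pi$ within its packet \cite{GT}, we assume that $\pi_\ell$ is generic for every prime $\ell$. Let $S$ consist of $2$ and the primes at which $\pi$ or $E$ ramifies. Fix a prime $p\notin S$, an isomorphism $\C\simeq\overline\Q_p$, and the ring of integers $\cO$ of a large finite extension of $\Q_p$, with uniformizer $\varpi$. Let $\rho_\pi\colon\Gamma_\Q\to\GSp_4(\cO)$ be the Galois representation of $\pi$ and $\fsp$ its adjoint representation. Put
\[
W=\rho_\pi^{\mathrm{st}}\otimes\xi,\qquad \Sel(W)=H^1_f(\Q,W\otimes\Q_p/\Z_p).
\]
Let $\xi(p),\gamma_1^{\pm1},\gamma_2^{\pm1}$ be the Satake parameters of $\St(\pi)\otimes\xi$ at $p$, with $\val\gamma_1\leq\val\gamma_2\leq0$. Put $u_i=p^{k_i-i}\gamma_i$ and $u=u_1u_2$. A bar denotes reduction modulo $\varpi$. The hypotheses are:
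\begin{itemize}
\item[(LP)] $p>2(k_1+k_2)$, and $\ell^{2i}\not\equiv1\pmod p$ for $\ell\in S$ and $1\leq i\leq7$.
\item[(Irr)] $\overline W$ is absolutely irreducible on $\Gamma_{E(\zeta_p)}$.
\item[(Min)] For $\ell\in S$ we have $H^0(\Q_\ell,(\overline{\mathfrak{sp}}_4\oplus\overline W)(1))=0$, and $\pi_\ell$ has absolutely irreducible reduction.
\item[(Ord)] $u$ is a unit, i.e.\ the eigenvalue of $T(p)$ is a unit. If $k_2\leq4$, we also require that $u_1,u_2,u_1u_2$ be units not congruent to $\pm1$.
\end{itemize}
Let $P_\pi$ be the Petersson norm divided by the congruence number (\S\ref{periods}). Let $\Pm$ be Deligne's period of the motive of $W(1)$, computed in integral bases (\S\ref{motive}). Our main result is the following (see \S\ref{conclusion}).

\begin{theorem*}
Assume \textup{(LP)}, \textup{(Irr)}, \textup{(Min)} and \textup{(Ord)}. Then, up to units in $\cO$,
\[
\frac{L(1,\St(\pi)\otimes\xi)}{\Pm}
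=\frac{L(1,\St(\pi)\otimes\xi)}{(2i\bpi)^{k_1+k_2}P_\pi}
=\chi(\Sel(W)).
\]
Here $L$ is the product of the usual Euler factors over all primes, and $\bpi=3.14\ldots$. Without \textup{(Ord)}, the first equality still holds and $\chi(\Sel(W))$ divides both quotients.
\end{theorem*}

\begin{remark*}
We comment on the hypotheses.
\begin{enumerate}
\item (LP) excludes finitely many $p$. So does (Irr), unless $\pi$ is an automorphic induction or a symmetric cube \cite[Theorem 1.2]{We}. So does the second half of (Min): all subquotients of the reduction have fixed vectors under one pro-$\ell$ group \cite[II.5]{Vi}, and an absolutely simple Hecke module over a number field remains so modulo almost all primes.
\item By purity, the first half of (Min) holds for almost all $p$ at which the monodromy operators keep their Jordan type modulo $\varpi$. It generalizes the condition ($N$-Min) of \cite{Zh}. For example, let $\pi$ have level one and $k_2\geq5$, and suppose it is not a symmetric cube. Then for every $E$ the formula holds at all but finitely many primes where $T(p)$ acts by a unit.
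\item The prime $p$ may split or be inert in $E$. We do not treat the primes excluded by (LP) and (Min), nor representations ramified at $p$. At non-ordinary primes the reverse divisibility is not proved.
\end{enumerate}
\end{remark*}

Under our hypotheses the Tamagawa factors are units (\S\ref{conclusion}). The theorem thus proves, at these primes, the following case of the conjecture of Bloch and Kato \cite{BK}, which is left open in \cite{Zh}.

\begin{conjecture*}
Suppose that $\overline W$ is irreducible. Then, up to units in $\cO$,
\[
L(1,\St(\pi)\otimes\xi)/\Pm=\chi(\Sel(W))\prod_\ell\mathrm{Tam}_\ell(W(1)).
\]
\end{conjecture*}

The idea of reaching a Selmer group through congruences between a functorial lift and other forms goes back to Hida; see \cite{HT}. Tilouine and Urban \cite{TU} used it to prove the Bloch--Kato formula for even quadratic twists of the adjoint of an elliptic modular form. For $\GL_3$ and $\rU_3$, Ricoul \cite{Ri} obtains one divisibility, with automorphic periods. The use of $\rO_6$ and $\rU_4$ for the present problem is due to Zhang. The known proofs that a theta lift is non-zero modulo $p$, such as \cite{HN}, rest on toric periods.

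Our argument is of a different kind. Let $\varpi^b$ be the exact power dividing the normalized theta lifts of $\pi$ to $\rO_6$, so that $b\geq0$. Let $s_W$ be the length of $\Sel(W)$ and $l$ the valuation of the normalized $L$-value. We prove
\[
s_W+2b\ \leq\ l\ \leq\ s_W+b ,
\]
which forces $b=0$. The left inequality refines the method of \cite{Zh}. For the right one we take a primitive form on $\rO_6$ and lift it back to the symplectic tower. In genus $2$ the lift is divisible by $\varpi^{l-b}$. In genus $5$ it is primitive, because some Fourier coefficients are essentially values of the form. This yields an Eisenstein congruence on $\Sp_{10}$ modulo $\varpi^{l-b}$. We convert it into Selmer classes by a variant of the lattice construction of Ribet, Wiles and Urban \cite{Wi,Ur}. When $p$ splits there is a trivial zero, which we handle with a device of Dasgupta and Kakde \cite{DK}.

We use Arthur's classification \cite{Ar}. For the results on which it depends, see \cite{AG,HD}.

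Section 2 concerns Siegel modular forms and compares the two periods. Section 3 proves an inner product formula which is exact up to units. Section 4 chooses the local sections. Section 5 applies an $R=\T$ theorem on $\rU_4$. Section 6 constructs the Eisenstein congruence and proves the theorem.

\subsection*{Notations}
\begin{enumerate}
\item We normalize $\val\varpi=1$ and write $x\sim y$ if $x/y$ is a unit. We enlarge $\cO$ when needed. When dealing with smooth representations of $\ell$-adic groups we extend scalars to its maximal unramified extension. By (LP), the compact open subgroups at $S$ of all groups below have pro-order prime to $p$, so their volumes are units. We put $\Q_S=\prod_{\ell\in S}\Q_\ell$. Automorphic forms are spherical outside $S$ unless we say otherwise.
\item $D_\ell\supset I_\ell$ are decomposition and inertia groups. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$ and corresponds to $|\cdot|$. We abbreviate Fontaine--Laffaille to FL. The lengths of $\Sel(W)$ and $\Sel(\fsp)$ are $s_W$ and $\sad$; they are finite by Proposition~\ref{U4}.
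\item $\lambda=(k_1-3,k_2-3)$, $|\lambda|=\lambda_1+\lambda_2$ and $w_0=|\lambda|+3$. The Schur functor $\mathbb S$ of $\lambda$ is a direct summand of a tensor power over $\Z_{(p)}$.
\item $V=E^3$, with the quadratic form $Q(x)=\sum N_{E/\Q}(x_i)$ and the lattice $L=\cO_E^3$. For $x\in V^n$ we write $Q(x)$ for the Gram matrix. Each $V_\ell$ is the sum of two hyperbolic planes and $(E_\ell,-N)$.
\item $\psi$ is the standard character of $\A/\Q$, $m(a)=\mathrm{diag}(a,{}^ta^{-1})\in\Sp_{2n}$, and $\delta=\mathrm{diag}(1,1,-1,-1)$.
\end{enumerate}

\section{Modular forms on $\GSp_4$}

\subsection{Siegel modular forms}\label{forms}
We use holomorphic forms on $\Sp_{2n}$ of weight
\[
\kappa=(k_1+w,k_2+w,3+w,\dots,3+w),
\]
with values in $\mathbb S(\C^n)\otimes\det^{3+w}$. For $g\in\Sp_{2n}(\A_f)$, let $A_F(T,g)$ be the $T$-th Fourier coefficient of the translate of $F$ by $g$. Then
\begin{equation}\label{levi}
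A_F(T,m(a)g)=\kappa({}^ta)^{-1}A_F({}^taTa,g)\qquad(a\in\GL_n(\Q)).
\end{equation}
We call $F$ \emph{integral} if $A_F(T,g)\in\mathbb S(\cO^n)$ whenever $g_p=1$. Congruences between forms refer to these coefficients. The same definitions apply to $\mathrm{PGSp}_4$.

Let $H$ be $\Sp_4$ or $\SO(V)$, and let $H'=H/\mu_2$ be its projective similitude group. Let $f$ be a form on $H$ invariant under $\mu_2(\A)$, and let $K\subset H'(\A_f)$ be hyperspecial outside $S$ and small at $S$. An element of $H'(\Q)\cap H(\A)K$ has a positive similitude factor with even valuations, so it comes from $H(\Q)$. Hence $f$ has a unique \emph{extension by zero}, of level $K$ and supported on $H'(\Q)H(\A)K$. This operation preserves integrality, and up to a unit it is adjoint to restriction.

By (Irr), $\overline\rho_\pi$ is absolutely irreducible on $\Gamma_{E(\zeta_p)}$. It has no non-trivial quadratic self-twist over $E$ or $\Q$. Indeed, $\mathrm{End}(\overline\rho_\pi)=1\oplus\overline\rho^{\,\mathrm{st}}_\pi\oplus\wedge^2\overline\rho^{\,\mathrm{st}}_\pi$, and an irreducible representation of odd dimension has no non-zero semi-invariant alternating form.

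\subsection{Periods and congruence ideals}\label{periods}
Let $\cM\supset\cS\supset\pi_\cO$ be the integral forms of weight $(k_1,k_2)$ on $\mathrm{PGSp}_4$, the cuspidal ones, and those in $\pi$. By (Min), any stable lattice in $\pi_S=\bigotimes_{\ell\in S}\pi_\ell$, such as $\pi_\cO$, is generated under $\GSp_4(\Q_S)$ by any primitive vector.

On either $\mathrm{PGSp}_4$ or $\Sp_4$, define the bilinear Petersson product
\[
B(F,G)=\int F(g)\cdot G(\delta g\delta)\,dg .
\]
The dot is the standard form on tensors. The measure is $\det Y^{-3}dX\,dY$ on the Siegel half-space and gives the standard maximal compact subgroups volume one. For $F\in\pi$, the extension by zero of $F|_{\Sp_4}$ is the average of the twists of $F$ over a finite group of quadratic characters. Since $\pi$ has no self-twist, the two products agree on $\pi$ up to a unit.

As in \cite[\S2.2]{Zh}, the period $P_\pi$ is a generator of $B(\pi_\cO,\cS)$, which has rank one by Schur's lemma. This module equals $B(F,\cS^K)$ for any primitive $F\in\pi_\cO^K$, so it can be computed at any level.

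Identify quadratic forms on the symplectic space $\Q_\ell^4$ equivariantly with the dual of $\fsp(\Q_\ell)$; the scalar is fixed in Lemma~\ref{zeta}. In symplectic coordinates, the form $\mathfrak q=x_1y_2-x_2^2$ is regular nilpotent. For large $m$ let $\be$ be the product over $\ell\in S$ of the idempotents attached to the characters
\[
\exp X\longmapsto\psi(\ell^{-2m}\langle X,\mathfrak q\rangle),\qquad X\in\ell^m\fsp(\Z_\ell).
\]
By \cite{MW,Va}, for large $m$ the rank of $\be$ on an irreducible representation is the dimension of its space of Whittaker functionals. Thus $\be$ kills the other members of the packet of $\pi_S$, and $\be\pi_\cO=\cO F_0$ with $F_0$ primitive.

\begin{lemma}\label{local}
Let $\ell\in S$ and $X\in\{W,\fsp,\cO(\xi)\}$. Every class in $H^1(\Q_\ell,X\otimes\Q_p/\Z_p)$ is finite. Moreover $L_\ell(1,\St(\pi)\otimes\xi)$ is a unit.
\end{lemma}
\begin{proof}
By (Min), (LP) and local duality, $H^2(\Q_\ell,\overline X)=0$. So the group is the image of $H^1(\Q_\ell,X[1/p])$, which equals $H^1_f$ by the Euler characteristic formula. If the Euler factor were not a unit, $\overline W(1)$ would have a $D_\ell$-fixed vector.
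\end{proof}

At $p$, the finite classes of these modules are the FL classes, by (LP) and \cite[Lemma 4.5]{BK}.

\begin{lemma}\label{siegel}
We have $B(\pi_\cO,G)\subset P_\pi\cO$ for every integral form $G$ on $\Sp_4$, and $B(\pi_\cO,F_0)\supset\varpi^{\sad}P_\pi\cO$.
\end{lemma}
\begin{proof}
For the first assertion, average $G$ over the center and extend by zero, so that $G\in\cM$. Non-cuspidal eigensystems have reducible standard Galois representations. Hence $\cM$ and $\cS$ have the same localization at the maximal ideal of $\pi$, and the assertion follows.

Fix a level. Let $\T^{\mathrm s}$ be the localized Hecke algebra away from $S\cup\{p\}$, and $\wp$ the prime of $\pi$. By Carayol's lemma, $\T^{\mathrm s}$ carries a self-dual FL deformation of $\overline\rho_\pi$ with fixed multiplier, and it is generated by the traces. By Lemma~\ref{local}, the dual of $\wp/\wp^2$ embeds in $\Sel(\fsp)$. Since the Fitting ideal of $\wp$ annihilates $\wp$, the projector $e_\wp$ onto the eigenspace satisfies $\varpi^{\sad}e_\wp\in\T^{\mathrm s}$.

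The eigenspace is the sum of the members of the packet, each with multiplicity one \cite{GT}. Let $\mathrm{pr}_\pi$ be the projection onto $\pi$, and $\Lambda=\varpi^{\sad}\mathrm{pr}_\pi\cS$. Then $\be\Lambda=\varpi^{\sad}\be e_\wp\cS\subset\pi_\cO$. As $\be\Lambda$ generates $\Lambda$, we get $\Lambda\subset\pi_\cO$. Therefore
$B(\pi_\cO,F_0)=B(\pi_\cO,\pi_\cO)\supset B(\pi_\cO,\Lambda)=\varpi^{\sad}P_\pi\cO$.
\end{proof}

\subsection{The motivic period}\label{motive}
Take a Siegel threefold of neat level $K$ with $\pi_f^K\neq0$, and the local system of highest weight $\lambda$. The $\pi_f$-part of its interior cohomology in degree $3$ is $M\otimes\pi_f^K$. Here $M$ has rank $4$, with Betti, de Rham and $p$-adic realizations and an alternating pairing to $\Q(-w_0)$. Its Hodge degrees are $w_0,k_1-1,k_2-2,0$.

A Galois-stable lattice in $M_p$ is unique up to scaling, and we scale the pairing to be perfect on it. It determines a Betti lattice $M_B$ and, by FL theory, a de Rham lattice $M_{\mathrm{dR}}$. Put $M^{\mathrm{st}}=(\wedge^2M)_{\mathrm{prim}}(w_0)$. We define $\Pm$ as the determinant, in integral bases, of
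\[
(M^{\mathrm{st}}\otimes\xi)(1)_B^+\otimes\C\longrightarrow\big((M^{\mathrm{st}}\otimes\xi)(1)_{\mathrm{dR}}/\Fil^0\big)\otimes\C .
\]
The next result is an integral form of period relations of the type studied in \cite{Yo,Ha}. Compare \cite{DFG} for $\GL_2$.

\begin{proposition}\label{mot}
$\Pm\sim(2i\bpi)^{k_1+k_2}P_\pi$.
\end{proposition}
\begin{proof}
Let $H_c$ and $H$ be the integral cohomology in degree $3$, with and without compact supports. As $w_0\leq p-2$, Faltings' theorem \cite[Theorems 4.1, 5.3]{Fa} applies (see \cite{MT} for Siegel varieties). It says that the Hodge spectral sequences degenerate, and that the logarithmic de Rham realizations are the FL modules of the \'etale ones. In particular $\Fil^{w_0}$ consists of the integral cusp forms for $H_c$, and of the integral modular forms for $H$.

Let $\Lambda_1$ be the intersection of the $\pi_f$-part with the image of $H$, and $\Lambda_2$ the projection of $H_c$ to the $\pi_f$-part. These lattices are dual under Poincar\'e duality. Since $\overline\rho_\pi$ is absolutely irreducible, $\Lambda_i=M\otimes N_i$ for dual lattices $N_i\subset\pi_f^K$. This holds in each realization, the FL functor being exact and fully faithful.

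Choose a basis $\omega_1,\dots,\omega_4$ of $M_{\mathrm{dR}}$ adapted to the Hodge filtration, with $\omega_1\in\Fil^{w_0}$. Morphisms of FL modules are strict, so
\[
\omega_1\otimes N_1=\pi_\cO^K,\qquad\omega_1\otimes N_2=\mathrm{pr}_\pi\cS^K .
\]
On the family $\C^2/(\Z^2+Z\Z^2)$, the class of a form $F$ is $(2i\bpi)^{w_0}F(Z)\,dz^{\otimes|\lambda|}\,dZ$. Complex conjugation $c$ acts on the threefold by $(Z,g)\mapsto(-\overline Z,\delta g)$. So the Betti pairing of $F$ with $cG$ is a unit times $(2i\bpi)^{2w_0}B(F,G')$, where $G'$ is the right translate of $G$ by $\delta\in\GSp_4(\widehat\Z)$. For the Betti pairing on $M$ we conclude that
\[
\langle\omega_1,c\omega_1\rangle\sim(2i\bpi)^{2w_0}P_\pi .
\]
Comparison with the de Rham pairing gives $\langle\omega_2,\omega_3\rangle\sim(2i\bpi)^{w_0}$ and $\langle\omega_1,\omega_2\rangle=\langle\omega_1,\omega_3\rangle=0$.

Since $w_0$ is odd, the eigenspaces $M_B^\pm$ are Lagrangian. Write $\omega_i=a_i+b_i$ accordingly, and $s_{ij}=\langle a_i,b_j\rangle$. Then $\langle\omega_i,\omega_j\rangle=s_{ij}-s_{ji}$ and $s_{11}\sim\langle\omega_1,c\omega_1\rangle$. The module $\Fil^1M^{\mathrm{st}}_{\mathrm{dR}}$ has basis $\omega_1\wedge\omega_2,\ \omega_1\wedge\omega_3$, and $(M^{\mathrm{st}}_B)^-=(\wedge^2M_B^+\oplus\wedge^2M_B^-)(w_0)$. The projection of the first to the second has determinant
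\[
(2i\bpi)^{-2w_0}\big[(s_{11}s_{23}-s_{13}s_{21})-(s_{11}s_{32}-s_{12}s_{31})\big]
=(2i\bpi)^{-2w_0}s_{11}\langle\omega_2,\omega_3\rangle .
\]
This is a unit times $(2i\bpi)^{w_0}P_\pi$. The period matrix of $M^{\mathrm{st}}$ is an isometry of unimodular lattices, so its determinant is a unit. By Jacobi's formula for complementary minors, $(M_B^{\mathrm{st}})^+\to M^{\mathrm{st}}_{\mathrm{dR}}/\Fil^1$ has the same determinant up to a unit. Twisting by $\xi(1)$ multiplies it by $(2i\bpi)^3$ and by a power of the Gauss sum of $\xi$, which is a unit.
\end{proof}

\section{Theta correspondence and inner product formula}

\subsection{Theta lift}
Let $\mathcal H\subset\mathbb S(V^\vee)$ be the space of traceless tensors, of highest weight $(\lambda_1,\lambda_2,0)$. This weight is in the lowest alcove. So the lattice $\mathcal H(\cO)$ defined by $L_p$ has irreducible reduction, and the form $(\cdot,\cdot)$ induced by $Q$ is perfect on it.

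A form on $\rO(V)$ is a smooth function $f\colon\rO(V)(\A_f)\to\mathcal H(\C)$ with $f(\gamma h)=\gamma f(h)$ for rational $\gamma$. It is \emph{integral} if $h_p^{-1}f(h)\in\mathcal H(\cO)$ for all $h$. Give $\rO(\widehat L)$ volume one. The pairing
\[
\langle f,f'\rangle=\int_{\rO(V)(\Q)\backslash\rO(V)(\A_f)}(f(h),f'(h))\,dh
\]
is perfect on the integral forms of each level.

Let $\omega$ be the Weil representation, so that $\omega(m(a))\phi(x)=\xi(\det a)|\det a|^3\phi(xa)$. Our Schwartz functions on $V(\A_f)^n$ are always the characteristic function of $L_\ell^n$ at $\ell\notin S$. They are \emph{integral} if they are $\cO$-valued, a property preserved by $\Sp_{2n}(\A_f^p)$. A point $x\in V^n$ induces $x^*\colon\mathbb S(V^\vee)\to\mathbb S(\Q^n)$. The theta lift $\theta_n(f,\phi)$ is the holomorphic form of weight $(k_1,k_2,3,\dots,3)$ with coefficients
\begin{equation}\label{theta}
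A(T,g)=\int_{\rO(V)(\Q)\backslash\rO(V)(\A_f)}\ \sum_{x\in V^n,\ Q(x)=T}(\omega(g)\phi)(h^{-1}x)\;x^*f(h)\,dh .
\end{equation}
It is integral if $f$ and $\phi$ are.

For $F\in\pi_\cO$, define $\theta^*(F,\phi)$ by $\langle\theta^*(F,\phi),f\rangle=B(F,\theta_2(f,\phi))$ for all $f$. It is invariant under $\mu_2(\A_f)$, since $-1\in\rO(V_\ell)$ and $-1\in\Sp_4(\Q_\ell)$ act in the same way on $\phi$. By the unramified theta correspondence \cite{Ra}, it is an eigenform outside $S$ with the Satake parameters of $W\oplus1$. Its lifts to $\Sp_{10}$ are eigenforms with the parameters of $\xi\otimes W_5$, where
\begin{equation}\label{W5}
W_5=W\oplus1\oplus\bigoplus_{j=-2}^{2}\epsilon^j .
\end{equation}

\subsection{Rallis inner product formula}
For Schwartz functions on $V(\Q_S)^2$ put
\[
Z(\phi_1,\phi_2)=\int_{\Sp_4(\Q_S)}(\omega(g^{-1})\phi_1,\phi_2)\,\pi(g)\,dg ,
\]
using the bilinear $L^2$-pairing. The integral converges because $\pi_S$ is tempered. Computing the archimedean factor through the formal degree is an idea of Z.~Liu \cite{Li}.

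\begin{proposition}\label{rallis}
There is a non-zero constant $\cL\sim\bpi^{-k_1-k_2}L(1,\St(\pi)\otimes\xi)$ such that, for all $F\in\pi_\cO$ and all $\phi_1,\phi_2$,
\[
\theta_2(\theta^*(F,\phi_2),\phi_1)=\cL\cdot\big(Z(\phi_1,\phi_2)F\big)\big|_{\Sp_4}.
\]
\end{proposition}
\begin{proof}
Let $P$ run over a real orthonormal basis of $\mathcal H$, and put $\varphi_P(x)=x^*P\,e^{-2\bpi\tr Q(x)}$. The left side is the integral of $F$ against the restriction to $\Sp_4\times\Sp_4$ of a theta integral for $(\Sp_8,\rO(V))$. Its archimedean datum $\sum_P\varphi_P\otimes\varphi_P$ is $\rO(V)(\mathbb R)$-invariant. By the Siegel--Weil formula for anisotropic spaces \cite{KR}, this theta integral is the value at $s=1/2$ of the associated Siegel Eisenstein series, times the mass of $L$. Since $\SO_6(\mathbb R)$ has volume $\sim\bpi^9$, the mass formula shows that the mass is a unit times
\[
\bpi^{-9}\zeta^S(2)\,\zeta^S(4)\,L^S(3,\xi).
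\]
The doubling method \cite{GPR} unfolds the integral of $F$ against the Eisenstein series into a product of local operators. At $S$ the operator is $Z(\phi_1,\phi_2)$. The other primes contribute
\[
L^S(1,\St(\pi)\otimes\xi)\big/\zeta^S(2)\,\zeta^S(4)\,L^S(3,\xi).
\]

The components of $\varphi_P$ span the lowest $K$-type of a holomorphic discrete series of weight $(k_1,k_2)$ \cite{KV}. By Schur orthogonality, the archimedean operator is the scalar
\[
\dim\mathcal H\cdot\dim\mathbb S(\C^2)\cdot\|\varphi\|^2/\mathrm{deg}.
\]
Here $\varphi$ is the component of a $\varphi_P$ along a unit vector, and the formal degree is
\[
\mathrm{deg}\sim\bpi^{-3}(k_1-1)(k_2-2)(k_1-k_2+1)(k_1+k_2-3)\sim\bpi^{-3}.
\]
Both dimensions are units by Weyl's formula. We compute $\|\varphi\|$ on highest weight vectors. There the polynomial is, up to a unit, $z_1(x_1)^{\lambda_1-\lambda_2}\det(z_i(x_j))^{\lambda_2}$, where $z_1,z_2$ are two coordinates on $V(\mathbb R)=\C^3$. Hence
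\[
\|\varphi\|^2\sim\bpi^{-|\lambda|}\frac{(\lambda_1+1)!\,\lambda_2!}{\lambda_1-\lambda_2+1}\sim\bpi^{-|\lambda|}.
\]
The total power of $\bpi$ is $-9+3-|\lambda|=-k_1-k_2$. The Euler factors at $S$ are units by Lemma~\ref{local}. Finally $\St(\pi)$ is cuspidal on $\GL_5$ by (Irr), so the $L$-value is non-zero \cite{JS}.
\end{proof}

\section{Choice of local sections}

\subsection{Ramified places: genus $2$}

\begin{lemma}\label{zeta}
For integral $\phi_1,\phi_2$, the operator $Z(\phi_1,\phi_2)$ preserves $\pi_\cO$. Some finite sum of such operators equals $\be$.
\end{lemma}
\begin{proof}
We work at one prime $\ell$. Insert the variable $s$ in the doubling integral, and take a matrix entry with respect to the lattice and its dual. We obtain a power series in $\ell^{-s}$ whose coefficients are integrals of $\cO$-valued functions over compact open sets, so they lie in $\cO$. Its quotient by $L_\ell(s+\frac12,\St(\pi)\otimes\xi)$ is a polynomial (\cite{LR}, \cite[Theorem 5.2]{Ya}), again with coefficients in $\cO$. The Euler factor is a unit at $s=1/2$, which proves the first claim.

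For the second we use Howe's formula for the Weyl symbol of $\omega(g)$; see \cite{Th}. There is a partial Fourier transform $\phi_1\otimes\phi_2\mapsto\widehat\phi$ onto the Schwartz functions on $\mathrm{Hom}(\Q_\ell^4,V_\ell)$, bijective on integral functions, such that for $\det(g-1)\neq0$
\[
(\omega(g^{-1})\phi_1,\phi_2)=\vartheta(g)\int\psi\big(\langle C(g),Q\circ x\rangle\big)\,\widehat\phi(x)\,dx,
\qquad C(g)=2\,\frac{g+1}{g-1}.
\]
The function $\vartheta$ is locally constant with unit values. This formula fixes the scalar left open in \S\ref{periods}.

By the shape of $V_\ell$ there is an injective $x_0$ with $Q\circ x_0=\mathfrak q$. The map $x\mapsto Q\circ x$ is a submersion at $x_0$. Choose a lattice $\Lambda$ which its differential maps onto the dual lattice $\Lambda'$ of $\fsp(\Z_\ell)$. Let $\widehat\phi$ be the characteristic function of $\ell^{-m}x_0+\Lambda$. For large $m$, Hensel's lemma shows that the image of $\widehat\phi\,dx$ is a unit multiple of Haar measure on $\ell^{-2m}\mathfrak q+\ell^{-m}\Lambda'$.

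The matrix coefficient is then supported where $C(g)\in\ell^m\fsp(\Z_\ell)$, and there it is a constant unit times $\psi(\ell^{-2m}\langle C(g),\mathfrak q\rangle)$. Since $C(-\exp X)=X+O(X^3)$ and $\pi(-1)=1$, the operator is a unit times $\be$.
\end{proof}

By Lemma~\ref{siegel}, the forms $P_\pi^{-1}\theta^*(F,\phi)$ are integral for $F\in\pi_\cO$ and integral $\phi$. They are not all zero, by Proposition~\ref{rallis} and Lemma~\ref{zeta}. \emph{Let $\varpi^b$, $b\geq0$, be the largest power dividing all of them.}

\begin{lemma}\label{fixed}
There are $F\in\pi_\cO$, an integral $\phi$, and anisotropic ternary subspaces $Y_\ell\subset V_\ell$ for $\ell\in S$, such that $f=\varpi^{-b}P_\pi^{-1}\theta^*(F,\phi)$ is non-zero modulo $\varpi$ and is fixed by the compact groups $\rO(Y_\ell)$.
\end{lemma}
\begin{proof}
Choose an integral $f_0$ such that the pairing $(F,\phi)\mapsto\varpi^{-b}P_\pi^{-1}B(F,\theta_2(f_0,\phi))$ is non-zero modulo $\varpi$. Since $\overline\pi_S$ is self-dual, this gives a non-zero $\Sp_4(\Q_S)$-map $\overline\omega\to\overline\pi_S$. Let $\Pi$ be its image. It suffices to find an $\rO(Y_\ell)$-invariant $\phi$ with non-zero image.

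Let $N$ be the Siegel unipotent radical. The restrictions of $\mathfrak q$ to the Lagrangian planes $y_1=ax_2$, $y_2=ax_1$ are the forms $T_a=ax_1^2-x_2^2$. So, for a given $a\in\Q_S^\times$, some $\Sp_4(\Q_S)$-translate of $\overline F_0$ transforms under $N(\ell^{m+O(1)}\Z_\ell)$ by the character of $\ell^{-2m}T_a$, up to a fixed scalar. This vector survives in the coinvariants for some character $\psi_T$ of $N(\Q_S)$ extending that one. For large $m$, the form $T_\ell$ has the discriminant of $T_a$.

The translates of $\Pi$ by the elements $\mathrm{diag}(1,1,\nu,\nu)$ span $\overline\pi_S$, and these elements only rescale $T$. Hence $\Pi_{N,\psi_T}\neq0$ for some non-degenerate $T$ such that no $\det T_\ell/\det V$ is a square.

Now $\overline\omega_{N,\psi_T}$ surjects onto $\Pi_{N,\psi_T}$. It is the space of Schwartz functions on $\{Q=T\}$, which is the orbit of a point $x$ under $\rO(V)(\Q_S)$. The quaternary space $x_\ell^\perp$ has non-square determinant, so it is the sum of a hyperbolic and an anisotropic plane. It therefore contains an anisotropic ternary space $Y_\ell$.

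The functions on the orbit are spanned by translates of characteristic functions of sets $Kx$, with $K$ small and normalized by $\prod\rO(Y_\ell)$. One of them has non-zero image. Extend it to $V(\Q_S)^2$ and average over the corresponding conjugate of $\prod\rO(Y_\ell)$. This does not change it on the orbit, and gives the required $\phi$.
\end{proof}

We fix this form $f$ for the rest of the section.

\subsection{Ramified places: genus $5$}
Let $\ell\in S$. Let $N'$ be the unipotent radical of the parabolic subgroup of $\Sp_{10}$ which stabilizes the flag $\langle e_5\rangle\subset\langle e_4,e_5\rangle$. Its Levi subgroup is $\GL_1^2\times\Sp_6$. For $t=m(\mathrm{diag}(1,1,1,t_4,t_5))$ with $|t_5|\leq|t_4|\leq1$, let $U_{\ell,t}$ be translation by $t$ followed by averaging over $N'(\Z_\ell)$.

\begin{lemma}\label{eigen}
Let $y'$ be a basis of $Y_\ell^\perp$ and $K_\ell\subset\rO(V_\ell)$ a compact open subgroup. There is an integral $N'(\Z_\ell)$-invariant Schwartz function $\phi_\ell$ on $V_\ell^5$ such that
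\begin{enumerate}
\item $U_{\ell,t}\phi_\ell=\xi(t_4t_5)|t_4t_5|^3\phi_\ell$;
\item for all small enough $y''\in V_\ell^2$, the function $h\mapsto\phi_\ell(h^{-1}y',h^{-1}y'')$ is the characteristic function of $\rO(Y_\ell)K_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
The triples with non-degenerate Gram matrix and anisotropic complement form an open set, on which $\rO(V_\ell)$ acts properly. Choose a compact open subset $\mathcal U$ of it which meets the orbit of $y'$ in $K_\ell y'$. The function $(x',x'')\mapsto1_{\mathcal U}(x')$ on $V_\ell^3\times V_\ell^2$ is an eigenvector of each $\omega(t)$, with the eigenvalue in (1). Let $\phi_\ell$ be its average over $N'(\Z_\ell)$. Since $t$ contracts $N'(\Z_\ell)$, (1) holds.

Explicitly, $\phi_\ell(x)$ vanishes unless the last two rows of $Q(x)$ lie in a fixed lattice, and then
\[
\phi_\ell(x',x'')=\int_{\mathrm M_{2\times3}(\Z_\ell)}1_{\mathcal U}(x'+x''a)\,da .
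\]
On the support, the vectors of $x''$ have bounded inner products with a triple in $\mathcal U$, and bounded values of $Q$. The complement of the triple is anisotropic, so $x''$ is bounded, and hence so is $x'$. Thus $\phi_\ell$ is a Schwartz function. By properness, the $h$ occurring in (2) stay in a fixed compact set when $y''$ is small. So (2) follows from the case $y''=0$ by local constancy.
\end{proof}

\subsection{The place $p$}
Assume (Ord). Let $U_p$ be $p^{\sum\kappa_i}$ times translation by $m(p)$ at $p$, followed by averaging over the $\Z_p$-points of the Siegel unipotent radical. It acts on forms of Siegel parahoric level at $p$. By \eqref{levi}, for $p$-integral $T$ and $g_p=1$,
\begin{equation}\label{Up}
A_{U_pF}(T,g)=A_F(p^2T,m(p)^{-1}g),
\end{equation}
where $m(p)$ is now placed at the primes other than $p$.

Put $y_1=(p^2\gamma_1)^{-1}$ and $y_2=(p\gamma_2)^{-1}$. Weak admissibility gives $\val u_1\geq0$. With (Ord), it follows that $y_1,y_2\in\cO$ and $\xi(p)y_2\not\equiv1$. Let $c_j=2j+1$ if $p$ splits in $E$, and $c_j=1$ otherwise. Let $p^{-j|\lambda|}\tau_j$ be the eigenvalue on $f$ of the Hecke operator which sums over all unimodular lattices $L'\subset p^{-j}L_p$. The next lemma computes a mod $p$ Satake transform; compare \cite[\S5]{He}.

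\begin{lemma}\label{count}
For $j\geq1$ we have $\tau_j\equiv u^j(c_j-\xi(p)y_2c_{j-1})\pmod\varpi$.
\end{lemma}
\begin{proof}
Consider a unimodular lattice $\Lambda=\Z_pe\oplus\Lambda_1\oplus\Z_pe^*$ with $e,e^*$ a hyperbolic pair. Every unimodular lattice in the same space is uniquely of the form
\[
n(z)(p^{-\nu}\Z_pe\oplus\Lambda_1'\oplus p^\nu\Z_pe^*).
\]
Here $\Lambda_1'$ is unimodular, $z\in\Lambda_1[1/p]/p^{-\nu}\Lambda_1'$, and $n(z)$ is the unipotent element fixing $e$ with $n(z)e^*=e^*+z-Q(z)e$. Applying this twice to $L_p$ attaches integers $\nu_1,\nu_2\leq j$ to each $L'$. The Satake transform gives
\[
\tau_j=p^{j|\lambda|}\sum_{L'}(p^2\gamma_1)^{\nu_1}(p\gamma_2)^{\nu_2}=u^j\sum_{L'}y_1^{j-\nu_1}y_2^{j-\nu_2}.
\]

Put $n=j-\nu$ and $z'=p^jz$. The lattice above lies in $p^{-j}\Lambda$ if and only if $|\nu|\leq j$, $\Lambda_1'\subset p^{-j}\Lambda_1$, and
\[
z'\in(\Lambda_1'\cap p^{-\nu}\Lambda_1)/p^n\Lambda_1',\qquad Q(z')\equiv0\pmod{p^n}.
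\]
We count these $z'$ modulo $p$. For $n=0$ there is one. For $n\geq1$ it suffices to count the fixed points of scaling by $1+p\Z_p$. They are the $p^{n-1}z''$ with $z''$ in
\[
C=(\Lambda_1'\cap p^{1-j}\Lambda_1)/p\Lambda_1',
\]
subject to $Q(z'')=0$ if $n=1$. The space $C^\perp$ is the image of $p^j\Lambda_1$, so $C^\perp\subset C$ and $C\neq0$. Hence the count is divisible by $p$ if $n\geq2$, and also if $n=1$ and $C^\perp\neq0$.

In the remaining case $n=1$ and $\Lambda_1'\subset p^{1-j}\Lambda_1$. If $\Lambda_1$ has rank $2r$, the count is then $p^{2r-1}+\xi(p)(p^r-p^{r-1})$. This is $\equiv0$ for $r=2$ and $\equiv-\xi(p)$ for $r=1$. So only $(\nu_1,\nu_2)=(j,j)$ and $(j,j-1)$ contribute. Finally, $p^{-j}$ times the remaining binary lattice contains exactly $c_j$ unimodular lattices.
\end{proof}

\subsection{Summary}

\begin{proposition}\label{genus5}
Assume \textup{(Ord)}. Take the $\phi_\ell$ of Lemma~\ref{eigen}, with $K_\ell$ fixing $f$, and put $\Theta=\theta_5(f,\phi)$. There is a coordinate $\mu$ of a Fourier coefficient $A(T,g)$, with $g_p=1$, such that $\mu(\Theta)$ is a unit and
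\[
\mu\big((\xi(p)U_p)^j\Theta\big)=\tau_j\,\mu(\Theta)\qquad(j\geq0).
\]
\end{proposition}
\begin{proof}
Choose $h$ with $P=h_p^{-1}f(h)\not\equiv0$. The polynomial map
\[
(v_1,v_2)\longmapsto\det Q(v_1,v_2)\cdot(v_1,v_2)^*P
\]
is non-zero modulo $\varpi$ and has degree less than $p$. So it is non-zero modulo $\varpi$ at some $v_1,v_2\in L_p$.

An anisotropic ternary form over $\Q_\ell$ represents all square classes but one. Hence some product $n_0$ of primes in $S$ is represented by every $Y_\ell$. It is also represented by $L_p\cap\langle v_1,v_2\rangle^\perp$. Fix a prime $q\notin S\cup\{p\}$, and apply strong approximation away from $q$ to the quadric $Q=n_0$. After a small change of $h$ at $S\cup\{p\}$, we obtain $z\in V$ with $Q(z)=n_0$ and
\[
h_\ell^{-1}z\in Y_\ell\ \ (\ell\in S),\qquad h_\ell^{-1}z\in L_\ell\ \ (\ell\notin S\cup\{q\}),\qquad h_p^{-1}z\perp v_1,v_2 .
\]

Let $x$ be a rational basis of $z^\perp$ which spans the unimodular lattice $h_pL_p\cap z^\perp$, and let $T=Q(x)$. Then $x^*f(h)\not\equiv0$. By Witt's theorem and \eqref{theta}, for $a\in\GL_5(\A_f)$,
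\begin{equation}\label{coef}
A_\Theta(T,m(a))=\tfrac12\,\xi(\det a)|\det a|^3\int_{\rO(V)(\A_f)}\phi(h'^{-1}xa)\,x^*f(h')\,dh' .
\end{equation}
Take $a_p=1$. For the other $\ell\notin S\cup\{q\}$, let $xa_\ell$ be a basis of $h_\ell L_\ell\cap z^\perp$. For $\ell\in S$, let $h_\ell^{-1}xa_\ell=(y',y'')$ as in Lemma~\ref{eigen}. At $\ell\neq q$ the integrand is then supported on $h_\ell\rO(L_\ell)$ or $h_\ell\rO(Y_\ell)K_\ell$. These sets have unit volume, and $f$ is constant on them.

Regard $f$ as a function of a unimodular lattice $L'\subset V_q$, with the other components equal to those of $h$. Then \eqref{coef} is a unit times $\sum_{L'\supset\Lambda}x^*f(L')$, where $\Lambda$ is the span of $xa_q$.

Let $\Lambda_0=h_qL_q\cap z^\perp$. Its discriminant group is cyclic of odd prime power order. So the only $L'$ with $L'\cap z^\perp=\Lambda_0$ are $h_qL_q$ and its image under the reflection $\sigma$ in $z$. They give the same value of $x^*f$. Indeed, $\sigma$ is rational and fixes $x$, while $h_\ell^{-1}\sigma h_\ell$ fixes $f$ for every $\ell\neq q$. Thus the sum over these one or two lattices is non-zero modulo $\varpi$. By M\"obius inversion, the full sum is non-zero modulo $\varpi$ for some $\Lambda\supset\Lambda_0$. This fixes $a_q$ and $\mu$.

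Applying $U_p^j$ replaces $a_p$ by $p^j$ and multiplies by $p^{j(15+|\lambda|)}$. A unimodular $L'\subset V_p$ contains $p^jx$ if and only if its projection to $z^\perp$ lies in $p^{-j}h_pL_p$. Since $Q(L')\subset\Z_p$, this is equivalent to $L'\subset p^{-j}h_pL_p$. The last formula follows.
\end{proof}

\section{Transfer from $\rO_6$ to $\rU_4$}

Let $\rU_4$ be the unitary group of the Hermitian form $\mathrm{diag}(1,1,1,1)$ over $E$. Its adjoint group is $\SO(V)/\mu_2$ \cite[\S5.1]{Zh}, so $\mathcal H$ is a representation of $\rU_4$. We use the following case of \cite[Theorem 3.6.3]{LTXZZ}.

\begin{theorem}\label{RT}
Assume \textup{(LP)}. Consider the integral forms on $\rU_4$ of weight $\mathcal H$ and of a neat level, hyperspecial outside $S$. Let $\T^{\mathrm u}$ be a local component of their Hecke algebra away from $S\cup\{p\}$. Suppose that its residual representation is absolutely irreducible on $\Gamma_{E(\zeta_p)}$, and that all its local liftings at $S$ are minimally ramified. Then $\T^{\mathrm u}$ is the universal ring of conjugate self-dual deformations which are unramified outside $S\cup\{p\}$ and FL at $p$. It is a complete intersection, and the localized module of forms is free over it.
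\end{theorem}

\begin{proposition}\label{U4}
The lengths $s_W$ and $\sad$ are finite. Let $f_1,f_2$ be integral forms on $\rO(V)$, invariant under $\mu_2(\A_f)$, which are eigenforms with the parameters of $W\oplus1$. Then $\langle f_1,f_2\rangle\in\varpi^{s_W+\sad}\cO$.
\end{proposition}
\begin{proof}
At any level, the integral over $\rO(V)$ is a finite sum of integrals over $\SO(V)$ of translates by elements at $S$. Extend these translates by zero to the adjoint group $H'$. The space $H'(\Q)\backslash H'(\A_f)$ is the disjoint union of the image of $\rU_4(\A_f)$ and of its translate by an element at a ramified prime. The fibers of $\rU_4(\Q)\backslash\rU_4(\A_f)$ over the image are copies of $\rU_1(\Q)\backslash\rU_1(\A_f)$. Their volume is a unit times the class number $h_E$. So we may regard the $f_i$ as forms on $\rU_4$ with trivial central character, and we must show that their pairing lies in $h_E\varpi^{s_W+\sad}\cO$.

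Let $\rho$ be the Tate twist of $\rho_\pi|_{\Gamma_E}$ with multiplier $\epsilon^{-3}$. Let $r$ be the Galois representation of an eigensystem occurring in $f_i$. The Satake parameters at split primes give $\wedge^2r\simeq\wedge^2\rho$ and $\det r=\det\rho$. The two resulting homomorphisms to $\SO_6$ are conjugate in $\rO_6$. They are conjugate in $\SO_6$, because they fix a non-isotropic vector. Hence $r\simeq\rho\otimes\eta$ with $\eta^2=1$.

Distinct $\eta$ give distinct residual representations, by \S\ref{forms}. For every $\eta$, the adjoint representation of $\Gamma_\Q$ is $\fsp\oplus W\oplus\cO(\xi)$; see \cite[\S6.2]{Zh}. Its residual $H^2$ vanishes at $S$. So each local lifting ring at $S$ is formally smooth, and equals its minimally ramified quotient, which is smooth of the same dimension. Theorem~\ref{RT} therefore applies, and the components of $f_i$ at the maximal ideals are integral eigenforms.

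Let $\wp\subset\T^{\mathrm u}$ be the prime of one such component of $f_1$. The module $\wp/\wp^2$ is finite. By Lemma~\ref{local}, it is dual to $\Sel(\fsp)\oplus\Sel(W)\oplus\Sel(\cO(\xi))$. The last group contains the dual of the $p$-part of the class group of $E$. By Tate's theorem on complete intersections, the image of $\mathrm{Ann}(\wp)$ in $\T^{\mathrm u}/\wp=\cO$ is the Fitting ideal of $\wp/\wp^2$. It is thus contained in $h_E\varpi^{s_W+\sad}\cO$.

By freeness, the component of $f_1$ is a sum of elements $tf'$, with $t\in\mathrm{Ann}(\wp)$ and $f'$ integral. Such a $t$ is $(t\bmod\wp)$ times a spectral projector. So $\langle tf',f_2\rangle$ is $(t\bmod\wp)$ times the pairing of $f'$ with an eigencomponent of $f_2$, and that pairing is integral.
\end{proof}

\section{Selmer groups, Eisenstein congruences and $L$-values}

The first three subsections prove the following.

\begin{proposition}\label{eis}
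Assume \textup{(Ord)}, and let $f$ be as in Lemma~\ref{fixed}. If $\theta_2(f,\phi')\equiv0\pmod{\varpi^d}$ for every integral $\phi'$, then $d\leq s_W$.
\end{proposition}

We may assume $d\geq1$. Let $\Theta$ and $\mu$ be as in Proposition~\ref{genus5}.

\subsection{The congruence}
For $\ell\in S$ choose a subgroup of $\Sp_{10}(\Z_\ell)$ which fixes $\phi_\ell$ and has an Iwahori factorization with unipotent part $N'(\Z_\ell)$. Let $\cM_w$ be the module of integral forms of genus $5$, of this level and of weight $\kappa=(k_1+w,k_2+w,3+w,3+w,3+w)$, all of whose coefficients of rank at most $2$ vanish. The operators $U_{\ell,t}$ act on it and commute.

\begin{lemma}\label{lift}
For some large multiple $w$ of $(p-1)p^d$ there is $\Theta'\in\cM_w$ with $\Theta'\equiv\Theta\pmod{\varpi^d}$.
\end{lemma}
\begin{proof}
The coefficient of $\Theta$ at $(T_2\oplus0_3,g)$ is a coefficient of $\theta_2(f,\phi')$, where $\phi'=(\omega(g)\phi)(\cdot,\cdot,0,0,0)$. By \eqref{levi} and the Iwasawa decomposition, all coefficients of $\Theta$ of rank at most $2$ are therefore divisible by $\varpi^d$.

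Work with the Siegel scheme of a deep principal level over $\cO$. Let $\mathscr F$ be the direct image, from a toroidal to the minimal compactification, of the bundle of weight $(k_1,k_2,3,3,3)$. Let $\mathscr K\subset\mathscr F$ consist of the sections which vanish on the strata of toric rank at least $3$.

We recall their local structure (\cite[V.2]{FC}, \cite[\S1]{LiR}). At a closed point of a stratum of genus $r$, the completion $\widehat{\mathscr F}$ is the module of Fourier--Jacobi series $\sum_{\beta\geq0}\varphi_\beta q^\beta$, with $\beta$ of size $5-r$, invariant under a subgroup of $\GL_{5-r}(\Z)$. The submodule $\widehat{\mathscr K}$ is defined by $\varphi_\beta=0$ for $\operatorname{rank}\beta\leq2-r$.

The group preserves ranks, so the terms of $\Theta$ with $\operatorname{rank}\beta\leq2-r$ form an element of $\widehat{\mathscr F}$ by themselves. These terms involve only Fourier coefficients of rank at most $2$. By the $q$-expansion principle they are divisible by $\varpi^d$. Hence $\Theta$ is a global section of $\mathscr K+\varpi^d\mathscr F$.

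Multiply $\Theta$ by the $p^d$-th power of a lift of a large power of the Hasse invariant, and let $w$ be the weight of this factor. The coefficients do not change modulo $\varpi^d$. The Hodge line bundle is ample on the minimal compactification. By Serre vanishing, the product is $\Theta'+\varpi^dG$ with $\Theta'$ and $G$ global sections of the twists of $\mathscr K$ and $\mathscr F$. Finally, average $\Theta'$ over the level group.
\end{proof}

The Hecke operators away from $p$ and the operator \eqref{Up} act on coefficients by formulas independent of the weight. The module $\cO[U_p]\cM_w$ is finite over $\cO$. Let $\mathcal P$ be its localization at the following residual system: the eigenvalues of $\Theta$ for the spherical operators outside $S\cup\{p\}$ and for the $U_{\ell,t}$, and $\xi(p)u$ for $U_p$. Let $\Theta''$ be the component of $\Theta'$ in $\mathcal P$.

By Lemma~\ref{count}, the sequence $(\tau_j\bmod\varpi)_{j\geq1}$ satisfies the recurrence with polynomial $(X-u)^2$. So localizing does not change it:
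\begin{equation}\label{muj}
\mu\big((\xi(p)u^{-1}U_p)^j\Theta''\big)\equiv(c_j-\xi(p)y_2c_{j-1})\,\mu(\Theta)\pmod\varpi\qquad(j\geq1).
\end{equation}

Let $\T$ be the local $\cO$-algebra of endomorphisms of $\mathcal P$ generated by $U_p$ and the spherical operators outside $S\cup\{p\}$. Let $I$ be the annihilator of $\Theta''$ modulo $\varpi^d$, and $R=\T/I$.

\subsection{Hecke algebras and Galois representations}
Let $\Sigma$ be a cuspidal representation of $\Sp_{2n}(\A)$, holomorphic of weight $(\kappa_1,\dots,\kappa_n)$ with $\kappa_n>n$. We use two known results.
\begin{enumerate}
\item[(G1)] There is a self-dual Galois representation $r_\Sigma$ of dimension $2n+1$ and determinant $1$, de Rham with weights $0$ and $\pm(\kappa_i-i)$. At each prime, its Frobenius-semisimplified Weil--Deligne representation is the Langlands parameter attached to the local Arthur parameter. Where $\Sigma$ is unramified, $r_\Sigma$ is unramified or crystalline, with the Satake parameters as Frobenius eigenvalues. See \cite{Ar,CH,Ca}.
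\item[(G2)] That parameter and the Langlands parameter of $\Sigma_\ell$ have the same underlying representation of the Weil group. The monodromy operator of the first lies in the closure of the orbit of that of the second, under the centralizer of this representation \cite[Theorem 1.3]{HLLZ}.
\end{enumerate}

Filter $\cM_w\otimes\C$ by the least rank $n\in\{3,4,5\}$ of a non-zero coefficient. Taking constant terms embeds the $n$-th graded piece in a sum of representations induced from $\eta|\det|^{w+3}\boxtimes\Sigma$ on $\GL_{5-n}\times\Sp_{2n}$ (unnormalized induction). Here $\eta$ has finite order and $\Sigma$ is as above. To such a piece we attach
\[
r=r_\Sigma\oplus\bigoplus_{n<j\leq5}\big(\eta\epsilon^{w+3-j}\oplus\eta^{-1}\epsilon^{-w-3+j}\big).
\]
By unitarity, the Satake parameters of $\Sigma$ at $q$ have absolute values between $q^{-5}$ and $q^5$. As $w$ is large, different graded pieces have different eigensystems. Hence the spherical Hecke algebra outside $S$ acts semisimply.

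Consider an eigenform with Satake parameters $1,\beta_1^{\pm1},\dots,\beta_5^{\pm1}$ at $p$. By Bernstein's presentation, it is killed by the polynomial in $U_p$ with roots $p^{\sum(\kappa_i-i)}\prod\beta_i^{\pm1}$. If $p^{\sum(\kappa_i-i)}\prod\beta_i$ is a unit, weak admissibility forces $\val\beta_i<0$ for all $i$, so it is the only unit root. Thus $\T$ is reduced.

Write $\T[1/p]=\prod_i\cO[1/p]$, with representations $r_i$, and put
\[
\cV_i=r_i\otimes\xi\epsilon^{-w},\qquad\cV=\bigoplus_i\cV_i .
\]
By Chebotarev's theorem, the trace of $\cV$ takes values in $\T$. By \eqref{W5},
\begin{equation}\label{trace}
\tr\cV\equiv\tr W_5\pmod I .
\end{equation}

By (Ord), $W$ has a saturated $D_p$-stable isotropic submodule $W^+$ of weights $k_1-1$ and $k_2-2$, and $W^{+\perp}/W^+=\cO(\xi)$. No constituent of $\overline W{}^+$ occurs in $\overline W/\overline W{}^+$ or equals $\overline\epsilon^{\,j}$ with $|j|\leq2$. For $k_2\geq5$ this follows from the weights, and for $k_2\leq4$ we also use $u_i\not\equiv1$. Fix a geometric Frobenius $\Phi\in D_p$ with $\epsilon(\Phi)=1$. Then $\det(\Phi|W^+)=u$.

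\begin{lemma}\label{galois}
Each $\cV_i$ has the following properties.
\begin{enumerate}
\item It has no non-zero $\Gamma_\Q$-fixed vector.
\item For $\ell\in S$, it has an unramified $D_\ell$-quotient character with reduction $\overline\epsilon$.
\item It has $D_p$-stable subspaces $\Fil_2\subset\Fil_3\subset\Fil_5$ of dimensions $2,3,5$, with $\det(\Phi|\Fil_5)=\xi(p)U_p$. The line $\Fil_3/\Fil_2$ is unramified with trivial reduction. The residual constituents of $\Fil_2$ are those of $\overline W{}^+$, and those of $\Fil_5/\Fil_3$ are $\overline\epsilon^{\,-1}$ and $\overline\epsilon^{\,-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $n\geq3$, the Frobenius eigenvalues of $r_i$ at $q$ have absolute values $q^a$ with $|a|\leq w-1$. So $r_i$ does not contain $\xi\epsilon^w$.

(2) An eigenvector of the $U_{\ell,t}$ with non-zero eigenvalues survives in the Jacquet module along $N'$. The square root of the modulus character is $|t_5|^5|t_4|^4$. By Lemma~\ref{eigen}(1), the normalized Jacquet module of our induced representation therefore has an exponent
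\[
\xi\chi_2(t_5)\,\xi\chi_1(t_4),\qquad\chi_j\equiv|\cdot|^{-j}\pmod\varpi .
\]
The $\chi_j$ are unramified, since $\ell\not\equiv1\pmod p$.

The same exponent then occurs for $\Delta_1\times\dots\times\Delta_k\rtimes\Sigma_0$. Here $\Sigma_0$ is a discrete series, and the $\Delta_a$ are the inducing characters together with the remaining segments of the Langlands parameter of $\Sigma_\ell$. By the geometric lemma \cite{Ta}, each $\xi\chi_j$ comes either from a Jacquet module of $\Sigma_0$, or from an initial piece of some $\Delta_a$ or $\Delta_a^\vee$ read in decreasing order.

The characters in the cuspidal support of $\Sigma_0$ have the form $\eta'|\cdot|^a$, with $\eta'^2=1$ and $a\in\Z$, $|a|\leq5$ \cite{Xu}. If such a character equals $\xi\chi_j$, then $a=-j$ by (LP). By Casselman's criterion, no Jacquet module of $\Sigma_0$ begins with it. So neither character comes from $\Sigma_0$.

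Since $\chi_2\neq\chi_1|\cdot|$, the character $\xi\chi_1$ is the top of a segment. It therefore occurs in the kernel of the monodromy operator. By (G1) and (G2), the same is true for $r_i$. So $\xi\chi_1$ is a subrepresentation of $r_i|_{D_\ell}$, and self-duality gives (2).

(3) As $U_p$ is a unit, the crystalline Frobenius of $r_i$ has five eigenvalues whose product has the least valuation permitted by the Hodge polygon. Weak admissibility gives a subrepresentation $\Fil_5$ with the stated determinant. It is crystalline with weights $k_1-1,k_2-2,0,-1,-2$. By (LP), its residual constituents are FL with these weights.

By self-duality and \eqref{trace}, these constituents and their duals, together with $\xi$, make up $\overline W_5$. If $k_2\geq5$, they must be those of $\overline W{}^+$ and $1,\overline\epsilon^{\,-1},\overline\epsilon^{\,-2}$. If some $j=k_a-a$ is $1$ or $2$, there is one other possibility in weights $\pm j$: the character $\overline\epsilon^{\,j}$ and the weight $-j$ constituent of $\overline W$. This replaces $u_a$ by $u_a^{-1}$ in $\det(\Phi|\Fil_5)$. But that determinant is $\equiv u_1u_2$ by the definition of $\mathcal P$, and (Ord) excludes every such replacement.

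Finally, an extension of FL representations splits if every weight of the subobject is smaller than every weight of the quotient. So a lattice in $\Fil_5$ has a unique filtration of the stated type modulo each power of $\varpi$, and we pass to the limit. The line $\Fil_3/\Fil_2$ is crystalline of weight $0$, hence unramified.
\end{proof}

\subsection{Construction of Selmer classes}
Let $\cA$ be the image of $\T[\Gamma_\Q]$ in $\mathrm{End}(\cV)$. It is finite over $\cO$, and its simple modules are $\overline W$ and the $\overline\epsilon^{\,j}$ with $|j|\leq2$.

The representations $W$ and $\epsilon^j$ define a surjection $\T[\Gamma_\Q]\to\mathrm M_5(R)\times R^5$. It factors through $\cA$. Indeed, if $a$ acts as zero on $\cV$, then \eqref{trace} gives $\tr(aa'|W_5)=0$ in $R$ for all $a'$. As $p$ is odd, this forces $a$ to map to zero.

Lift the identity of $\mathrm M_5(R)$ and a diagonal matrix unit to idempotents $e_W\in\cA$ and $e\in e_W\cA e_W$. Since $p>11$, \eqref{trace} shows that an idempotent of $\cA$ has the same rank on each $\cV_i$ as on $\overline W_5$. In particular $e$ has rank one, and $e\cA e=\T e$ by taking traces. The map $e\cA e\to R$ is reduction modulo $I$.

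Given a set of simple residual $D_\ell$-modules, the image of $\cO[D_\ell]$ in $\cA$ contains an idempotent acting as $1$ on them and as $0$ on the others. For $\ell=p$, let $e_0$ be such an idempotent for the unramified modules. Let $e_+$ be one for $\overline\epsilon^{\,-1}$, $\overline\epsilon^{\,-2}$ and the constituents of $\overline W{}^+$. Let $\alpha\in\T[1/p]$ be the value of $\Phi$ on $\Fil_3/\Fil_2$.

\begin{lemma}\label{alpha}
We have $\alpha\in\T$, and $(\alpha-\xi(p))\Theta''\not\equiv0\pmod\varpi$.
\end{lemma}
\begin{proof}
The idempotent $e_+$ is $1$ on $\Fil_2$ and $\Fil_5/\Fil_3$, and $0$ on the other graded pieces. So $\beta=\det(1-e_++e_+\Phi\,|\,\cV)$ satisfies $\alpha\beta=\xi(p)U_p$. Now $\beta$ is a polynomial in traces. Hence $\beta\in\T$, and modulo $I$ it can be computed on $W_5$, where it equals $u$. Thus $\alpha\in\T$ and $\alpha\equiv\xi(p)u^{-1}U_p\pmod I$. By \eqref{muj}, whether $p$ splits or not,
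\[
\mu\big(\alpha(\alpha-\xi(p))\Theta''\big)\equiv2(1-\xi(p)y_2)\,\mu(\Theta)\not\equiv0\pmod\varpi .\qedhere
\]
\end{proof}

Choose $\bv\in\cV$ whose $i$-th component spans the line $e_0\Fil_3$ of $\cV_i$. Then $e_0\Phi\bv=\alpha\bv$. Let $J\subset\cA$ be the $\T$-span of the elements $g-1$, and put
\[
\cN=J\bv,\qquad\bc(g)=(g-1)\bv\in\cN .
\]
The ring $\cA/J$ is local, and its simple module is the trivial representation. So the idempotents $e_W$ and $1-e_0$ lie in $J$. The cocycle $\bc$ has three properties.
\begin{itemize}
\item[(a)] Its values generate $\cN$ over $\T$, and it is unramified outside $S\cup\{p\}$.
\item[(b)] $\bc(I_p)\subset\Fil_2\cap\cN$.
\item[(c)] If $\bc(g)=(g-1)y$ in a quotient of $\cN$, then $a\bv=ay$ there for all $a\in J$. In particular $y=e_0y$.
\end{itemize}

\begin{lemma}\label{cosocle}
$\cN=\cA e\cN$.
\end{lemma}
\begin{proof}
Otherwise $\cN$ has a quotient $\overline\epsilon^{\,j}$ with $|j|\leq2$. By (a), the image of $\bc$ is a non-zero cocycle. It is not a coboundary: this is clear for $j=0$, and follows from (c) for $j\neq0$. By (b) and Lemma~\ref{galois}(3), it vanishes on $I_p$.

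We claim that it vanishes on $I_\ell$ for $\ell\in S$. For $j\neq1$ this holds because $\ell^{j-1}\not\equiv1$. Let $j=1$. Let $t\in I_\ell$ generate the maximal pro-$p$ quotient, and let $e_1$ be an idempotent for the $D_\ell$-module $\overline\epsilon$. Put $x=e_1(t-1)$ and $n=\dim e_1\overline W$.

By (Min), $\overline W$ has no $D_\ell$-quotient $\overline\epsilon$, so $x$ has rank $n$ on $\overline W$. On the other hand $\dim e_1\cV_i=n+1$, and Lemma~\ref{galois}(2) shows that $x$ has rank at most $n$ on $\cV_i$.

Choose $x'\in e_W\cA e_W$ such that $x'x$ acts on $\overline W$ as an idempotent of rank $n$. Then $e'=\lim(x'x)^{k!}$ is an idempotent in $e_W\cA x$, of rank $n$ on each $\cV_i$. Comparing ranks gives $\ker e'=\ker x$. Hence $x=xe'\in\cA e_W\cA$.

Now $e_W\cA\bv\subset e_W\cN$, which maps to zero in $\overline\epsilon$. So $e_1\bc(t)=x\bv$ maps to zero. As $e_1$ is the identity on $\overline\epsilon$, this proves the claim.

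We have found a non-zero class in $H^1(\Q,\overline\epsilon^{\,j})$ which is unramified everywhere. So the $\overline\epsilon^{\,j}$-part of the $p$-class group of $\Q(\zeta_p)$ is non-zero. But it vanishes for $j=0,1$, for $j=-1$ by Herbrand's theorem, and for $j=2$ by reflection \cite[\S\S6.3, 10.2]{Wa}. It vanishes for $j=-2$ by Kurihara's theorem \cite{Ku}. This is a contradiction.
\end{proof}

Write $X_\infty=X\otimes\Q_p/\Z_p$ for a lattice $X$.

\begin{lemma}\label{greenberg}
A class in $H^1(\Q_p,W_\infty)$ whose image in $H^1(I_p,W_\infty/W^+_\infty)$ vanishes is finite.
\end{lemma}
\begin{proof}
The inertia invariants of $W_\infty/W^+_\infty$ are $\cO(\xi)_\infty$. So the image of the class modulo $W^+_\infty$ comes from an unramified class of $\cO(\xi)[1/p]$. This lifts to $H^1_f(\Q_p,W^{+\perp}[1/p])$, because $H^1_f$ is right exact on crystalline representations. After subtracting the lift, our class comes from $W^+_\infty$.

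Since $\overline W{}^+$ has no quotient $\overline\epsilon$, we have $H^2(\Q_p,W^+)=0$. So the class comes from $H^1(\Q_p,W^+[1/p])$. This space has dimension $2$, and so has its finite part.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{eis}]
By Lemma~\ref{galois}(1), $\cN$ has non-zero image in every $\cV_i$. By Lemma~\ref{cosocle}, the same holds for $e\cN$, which is therefore a faithful $\T$-module. Put $X=e\cN/Ie\cN$. Then
\begin{equation}\label{fitt}
\mathrm{Fitt}_R(X)=0 .
\end{equation}

Let $\mathfrak k$ be the kernel of $\cA\to\mathrm M_5(R)$. By Lemma~\ref{cosocle}, $e\mathfrak k\cN=e\mathfrak ke\cN=Ie\cN$. Hence $\cN/\mathfrak k\cN\simeq W\otimes_\cO X$. We now view $\bc$ as a cocycle with values in $W\otimes X$. By (b), it maps $I_p$ into $W^+\otimes X$.

By Lemmas~\ref{local} and \ref{greenberg}, every $\cO$-linear map $X\to\cO[1/p]/\cO$ sends the class of $\bc$ into $\Sel(W)$. Dualizing gives a map $\Sel(W)^\vee\to X$. Let $X_1$ be the $R$-span of its image. Then $\varpi^{s_W}\in\mathrm{Fitt}_R(X_1)$.

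Put $X_2=X/X_1$ and embed it in a sum of copies of $\cO[1/p]/\cO$. The class of $\bc$ in $W\otimes X_2$ dies under this embedding. Since $H^0(\Q,\overline W)=0$, it is already trivial. So $\bc(g)=(g-1)y$ with $y\in W\otimes X_2$.

By (c), $y\in e_0W\otimes X_2$. The module $e_0W$ has rank one, and $e_0\Phi$ acts on it by $\xi(p)$. Write $y=y_0\otimes x$ with $y_0$ a generator of $e_0W$. By (a), $X_2=Rx$.

The element $a=e_W(e_0\Phi-\alpha)$ lies in $J$ and kills $\bv$. By (c), $0=ay=(\xi(p)-\alpha)y$. So $\alpha-\xi(p)\in\mathrm{Fitt}_R(X_2)$. With \eqref{fitt} we conclude that
\[
\varpi^{s_W}(\alpha-\xi(p))\in I .
\]
Thus $\varpi^{s_W}(\alpha-\xi(p))\Theta''\equiv0\pmod{\varpi^d}$, and Lemma~\ref{alpha} gives $d\leq s_W$.
\end{proof}

\subsection{Conclusion}\label{conclusion}

\begin{theorem}\label{main}
Assume \textup{(LP)}, \textup{(Irr)} and \textup{(Min)}. Then $\val(\cL/P_\pi)\geq s_W+2b$. If \textup{(Ord)} also holds, then $b=0$ and $\val(\cL/P_\pi)=s_W$.
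\end{theorem}
\begin{proof}
By Lemma~\ref{zeta}, write $\be=\sum_iZ(\phi_i,\phi_i')$ with integral Schwartz functions. By Lemma~\ref{siegel}, choose $F_1\in\pi_\cO$ with $\val B(F_1,F_0)\leq\sad+\val P_\pi$. Proposition~\ref{rallis} gives
\[
\cL\,B(F_1,F_0)=\sum_i\big\langle\theta^*(F_1,\phi_i),\theta^*(F_0,\phi_i')\big\rangle .
\]
By Proposition~\ref{U4}, the right side lies in $\varpi^{2b+s_W+\sad}P_\pi^2\cO$. This proves the inequality.

Now assume (Ord), and let $f=\varpi^{-b}P_\pi^{-1}\theta^*(F,\phi)$ be as in Lemma~\ref{fixed}. For every integral $\phi'$, Proposition~\ref{rallis} gives
\[
\theta_2(f,\phi')=\varpi^{-b}\,(\cL/P_\pi)\,Z(\phi',\phi)F ,
\]
and $Z(\phi',\phi)F$ is integral by Lemma~\ref{zeta}. Proposition~\ref{eis} yields $\val(\cL/P_\pi)-b\leq s_W$. Hence $s_W+2b\leq s_W+b$. Since $b\geq0$, we get $b=0$ and the equality.
\end{proof}

Theorem~\ref{main} and Propositions~\ref{mot} and \ref{rallis} prove the theorem of the introduction.

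It remains to check that the other terms in the Tamagawa Number Conjecture are trivial; we use the formulation of \cite[\S2.4]{DFG}. The global $H^0$-terms vanish by (Irr). For $\ell\in S$, the Tamagawa factor of $W(1)$ is the Fitting ideal of a quotient of $H^0(\Q_\ell,W_\infty(1))$, which is zero by (Min). At $p$, the Tamagawa factor relative to the FL lattice is trivial by \cite[Theorem 4.1(iii)]{BK} and (LP). Finally, $H^1_f(\Q,W(1)[1/p])=0$ by the Greenberg--Wiles formula, since $\Sel(W)$ is finite and $W(1)$ is critical. So the conjecture stated in the introduction holds under (LP), (Irr), (Min) and (Ord).

\end{document}
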